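\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\newtheorem*{corn}{Corollary}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\A{\mathbb{A}}
\def\e{\mathfrak{e}}\def\D{\mathcal{D}}\def\E{\mathcal{E}}\def\T{\mathcal{T}}
\def\wt{\widetilde}\def\wh{\widehat}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Lie}{Lie}

\title{$p$-adic twisted endoscopic transfer and base change for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove weak Langlands functoriality for the twisted endoscopic groups of an arbitrary quasi-split reductive group, for automorphic representations that are discrete series of sufficiently general weight at one real place. Nothing is assumed at the finite places. In particular, solvable totally real base change holds in regular weight for every reductive group with discrete series. The level of the transfer is bounded in terms of the level of the source, and we deduce $p$-adic transfers of the eigenvarieties of definite groups in any tame level. The main point is a positivity argument which rules out cancellation in the stable trace formula.
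\end{abstract}
\maketitle

\section{Introduction}

A homomorphism of $L$-groups should induce a morphism of eigenvarieties. Chenevier proved this for the Jacquet--Langlands correspondence \cite{Ch2}, and Ludwig for the Labesse--Langlands transfer \cite{Lu}, where $L$-packets intervene. The interpolation step is by now well understood (see \cite{Ha}, \cite{JN}). It needs two inputs: a classical transfer, and one tame level that receives the transfers of a dense set of classical points. In \cite{Lu} such a level is called Langlands compatible, and it is found by means of the multiplicity formulas of \cite{LL}.

For a general group there are no multiplicity formulas. Even for endoscopic homomorphisms the classical transfer does not follow formally from the stable trace formula. That formula writes the trace on $G$ as a sum over endoscopic groups. A given system of Hecke eigenvalues may contribute to several terms, and these might cancel.

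Earlier work avoids the problem in one of three ways. For classical groups one uses the known spectrum of $\mathrm{GL}_N$ (\cite{Ar2}, \cite{Sh2}), and some small groups can be handled by listing their endoscopic groups (\cite{Da}, \cite{Tri}). For general groups one assumes that there is a Steinberg component, so that a single term survives (\cite{La}, \cite{KrS}). Or one assumes that the representation is neither endoscopic nor Eisenstein (\cite[Cor.\ 7.3]{RW}).

In this paper we keep all the terms and show that they cannot cancel.

\subsection{Overview of the results}
Let $F$ be a number field and $G$ a quasi-split connected reductive group over $F$. Let $\theta$ be an automorphism of finite order that preserves an $F$-pinning; it may be trivial. Let $H$ be an endoscopic group of $(G,\theta)$ with a unitary $L$-embedding $\xi:{}^LH\to{}^LG$, and let $H'$ be any inner form of $H$. Consider the following condition on an infinitesimal character $\nu$ of $G$ at a real place:
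\begin{equation}\tag{R}
\alpha(\nu)\neq 1\quad\text{for every root $\alpha$ of }\wh G .
\end{equation}
For a discrete series representation of $G$ it says that the associated highest weight is regular. Singular $\nu$ are allowed.

\begin{thmn}[Theorem \ref{classical}]
Assume that the endoscopic datum is elliptic at a real place $v_0$. Let $\tau$ be a discrete automorphic representation of $H'(\A)$ such that $\tau_{v_0}$ is a discrete series representation, and such that the image under $\xi$ of its infinitesimal character satisfies {\rm(R)}. Then there is an automorphic representation $\pi$ of $G(\A)$ whose Satake parameters satisfy $c(\pi_v)=\xi(c(\tau_v))$ for almost all $v$. The level of $\pi$ and the set of exceptional places are bounded in terms of the level of $\tau$.
\end{thmn}

Examples are the transfer from $F_4$ to $E_6$, the transfers to $E_8$ from its endoscopic groups of types $D_8$ and $E_7\times A_1$, and cyclic base change of any degree. The last one can be iterated.

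\begin{corn}[Corollary \ref{bc}]
Let $H'$ be any connected reductive group over $F$, and $E/F$ a solvable Galois extension in which the real place $v_0$ splits. A discrete automorphic representation of $H'(\A)$ that is a discrete series of regular weight at $v_0$ has a weak base change in the discrete spectrum of the quasi-split inner form of $H'_E$.
\end{corn}

The bound on the level provides compatible tame levels, and we obtain the $p$-adic transfer.

\begin{thmn}[Theorem \ref{padic}]
Assume that $H'(F\otimes\R)$ is compact and that $G(F\otimes\R)$ has a compact Cartan subgroup. Let $\xi$ be as above, or the homomorphism of a solvable totally real base change. Let $p$ be a prime at which $F$, $G$ and $H$ split, outside a finite set depending only on $(G,H',\xi)$. Then every $p$-adic eigenvariety $\D$ of $H'$ admits a $p$-adic Langlands transfer $\zeta:\D\to\E$ to an eigenvariety of $G$.
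\end{thmn}

The proof has a global and a local part. Globally, we average over the inner forms that differ at $v_0$. This writes the stable trace formula of each endoscopic group as a sum of characters with \emph{non-negative} coefficients. Locally, we show that Whittaker-normalised transfers of non-negative stable characters never add up to zero, even when they come from different endoscopic groups. We detect them by Jacquet modules at the finite places and by leading exponents at the infinite places. We use neither a local Langlands correspondence for $p$-adic groups nor the signs in the twisted character identities for real groups.

Fourier inversion over inner forms goes back to \cite{LL}. We use it in the form given by the $K$-groups of Kottwitz and Arthur \cite{Ar1}; compare also \cite{Ta}. The compatibility of Jacquet modules with transfer is due to Hiraga \cite{Hi} and Xu \cite{Xu}, and the ascent of test functions appears in \cite{Sh1}. The interpolation follows \cite{Ch2} and \cite{JN}.

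Our results rest on the stabilisation of the twisted trace formula (\cite{Ar1}, \cite{MW}), and hence on the weighted fundamental lemma, whose proof is completed in the recent preprint \cite{HD}. The transfers are weak: we do not identify $\pi_v$ at the ramified places. Condition (R) is essential to the method. It excludes the non-tempered Arthur parameters, for which stable multiplicities can be negative.

\subsection{Outline of paper}
Section 2 states what we need from the theory of endoscopy. Section 3 contains the three positivity results. In Section 4 we combine them to prove the classical transfer with control of the level, and in Section 5 we interpolate it.

\subsection{Notation}
We write $\wt G=G\rtimes\theta$. An endoscopic datum $\e$ for $\wt G$ is meant in the sense of \cite{KS}, with trivial character $\omega$. It includes a quasi-split group $H$ and an element $s$ of the pinned torus $\wh T\subset\wh G$. The group $\wh H$ is the connected centraliser of $s\wh\theta$, with maximal torus $\wh T^{\wh\theta,0}$.

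For each datum we choose unitary auxiliary data. These give a central extension $H_1$ of $H$ by an induced torus, and a character of that torus. By \emph{functions on $\e$} and \emph{representations of $\e$} we mean those on $H_1$ with the corresponding central behaviour. If an $L$-embedding $\xi$ is given we take $H_1=H$.

Orbital integrals and characters are normalised by the square root of the Weyl discriminant. Jacquet modules $r_P$ are normalised. Archimedean test functions are finite under a maximal compact subgroup. Discrete series means square integrable modulo the centre, and $\Theta_\phi$ denotes the sum of the characters in a real discrete series packet $\phi$. The discrete spectrum is taken with respect to a unitary character of the connected split centre at infinity. This character is determined by the infinitesimal character and we suppress it.

\section{Preliminaries on endoscopy}

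\subsection{Transfer factors}
Let $k$ be a completion of $F$. The pinning and a fixed additive character of $\A/F$ determine Whittaker-normalised transfer factors $\Delta$ (\cite[\S5.3]{KS}, corrected in \cite{KS2}). We use the version adapted to the classical Langlands correspondence for tori. Every test function $f$ on $\wt G(k)$ has a transfer $f^\e$, of which only the stable orbital integrals are determined.

The factor $\Delta$ is a product of an $\epsilon$-factor and three terms I, II, III. The following properties are read off from their definitions.

\begin{enumerate}[($\Delta$1)]
\item Let $T$ be a $\theta$-admissible maximal torus of $G$, with fixed $a$-data and $\chi$-data. Let $T_\theta\cong T_H\subset H$ be an admissible embedding of its coinvariants. Let $t\in T(k)$, and let $\gamma\in H_1(k)$ lift the image of $t$. The terms I and II of $\Delta(\gamma,t\theta)$ depend on $\e$ and on the embedding only through the image of $s$ in $(\wh T_{\rm ad})_{\wh\theta}$. This image is Galois invariant. The term III is a quasi-character of $(t,\gamma)$. The $\epsilon$-factor depends on $H$ only through its minimal Levi subgroup.

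\item The definition involves $s$ only modulo $Z(\wh G)$ and is invariant under conjugation by $\wh G$. A change of auxiliary data multiplies $\Delta$ by a quasi-character of the fibre product of the two extensions of $H$. Hence an isomorphism $\beta:\e\to\e'$ induces bijections $\beta_*$ on functions and on irreducible representations, with
\[ f^{\e'}=\beta_*f^\e,\qquad \tr(\beta_*\pi')(\beta_*\varphi)=\tr\pi'(\varphi). \]
No constant appears here. This is where we use that $G$ is quasi-split.

\item Let $\wt M=M\rtimes\theta$ be a standard Levi subspace, and $\e_L$ a datum for $\wt M$ given by a Levi subgroup $L$ of $H$. On pairs related for $(\wt M,\e_L)$, the factors for $(\wt M,\e_L)$ and $(\wt G,\e)$ agree. Indeed the restricted roots outside $M$ are asymmetric, so for them we may take $a$-data $\pm1$ and trivial $\chi$-data. See also \cite[App.\ C]{Xu}.
\end{enumerate}

\subsection{Local harmonic analysis}
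A function is \emph{cuspidal} if its orbital integrals vanish at the non-elliptic strongly regular elements. Its transfers can be chosen cuspidal, and they are zero for non-elliptic data.

\begin{enumerate}[(H1)]
\item Let $k$ be $p$-adic and $\e$ elliptic. The automorphisms of $\e$ act on stable orbital integrals through a finite group. For every cuspidal $\varphi$ on $\e$ there is a cuspidal $f$ on $\wt G(k)$ such that, for all data $\e'$,
\[ f^{\e'}=\sum_{\beta:\e\to\e'}\beta_*\varphi . \]
The sum is over the finitely many maps induced by isomorphisms, and it is empty if $\e'\not\cong\e$. This is \cite[I.4.11--4.12]{MW}.

\item Let $k$ be archimedean. The transfer $f\mapsto\Theta(f^\e)$ of a stable virtual character $\Theta$ is a finite combination of twisted characters. If $\e$ is elliptic and $\Theta=\Theta_\phi$, it is a combination of elliptic tempered twisted characters. A non-zero combination of the latter is non-zero on some cuspidal function. See \cite[IV.1--IV.3]{MW}.
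\end{enumerate}

Now let $k$ be $p$-adic. A $k$-rational cocharacter $\mu$ of $G^\theta$ defines a parabolic subgroup $P=MN$, which we may conjugate to be standard. Let $\wt M^+$ be the set of $\delta\in\wt M(k)$ all of whose eigenvalues on $\Lie N$ have absolute value $<1$.

An element of $G(\bar k)$ that conjugates one element of $\wt M^+$ to another lies in $M(\bar k)$. To see this, pass to powers lying in $M$: their Newton cocharacters are positive on $N$, hence are conjugate under $M$ and have centralisers in $M$. Therefore $G(k)\times^{M(k)}\wt M^+\to\wt G(k)$ is an open embedding.

So a test function $h$ supported in $\wt M^+$ has an \emph{ascent} $h^\uparrow$ on $\wt G(k)$. It has the orbital integrals of $h$ on $\wt M^+$, and zero orbital integrals away from the conjugates of $\wt M^+$. Casselman's theorem (\cite{Ca}; \cite{Rog} in the twisted case) says that the characters of $\pi$ and $r_P\pi$ agree on $\wt M^+$. Thus
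\begin{equation}\label{cass}
\tr\pi(h^\uparrow)=\tr(r_P\pi)(h).
\end{equation}
The same applies to the groups $H_1$.

\subsection{The stable trace formula}
Let $\nu$ be an infinitesimal character of $G(F\otimes\R)$, and let $I_\nu^{\wt G}$ be the $\nu$-part of the discrete part of the trace formula. In any given level it is a finite combination of twisted characters of automorphic representations $\pi$. Each $\pi$ is a constituent of a representation unitarily induced from the discrete spectrum of a Levi subgroup. If $\theta=1$ and $\nu$ is regular at one place, only the discrete spectrum of $G$ contributes, with its multiplicities. Indeed the other terms have infinitesimal characters fixed by a non-trivial Weyl element.

By \cite{Ar1} and \cite[X.8.1]{MW} there are stable distributions $S^\e_{\nu'}$, depending only on $H_1$ and its central character, and constants $\iota(\e)>0$ such that
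\begin{equation}\label{stf}
I^{\wt G}_\nu(f)=\sum_{\e}\iota(\e)\sum_{\nu'\mapsto\nu}S^\e_{\nu'}(f^\e).
\end{equation}
Here $\e$ runs through the elliptic data. The transfer is taken for the canonical adelic factor, which is the product of our local factors. For $\theta=1$ the same identity holds for every inner form of $G$, with its own canonical adelic factor, and also with a fixed character on a central induced torus.

If $\nu'\mapsto\nu$, then $\nu$ acts on $\Lie\wh H\subset\Lie\wh G$ in the same way as $\nu'$. So (R) for $\nu$ implies (R) for $\nu'$.

We use the fundamental lemma (\cite{Ng}, \cite{LMW}) in the following form. There is a finite set of places $S_0$, containing the infinite ones, with this property. Let $v\notin S_0$, let $K_v$ be the hyperspecial subgroup defined by the pinning, and let $f_v=h*\mathbf 1_{K_v\theta}$ with $h$ spherical. If $\e$ is ramified at $v$ then $f_v^\e=0$. Otherwise pass to unramified auxiliary data by ($\Delta$2). Then
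\begin{equation}\label{fl}
\tr\pi'_v(f_v^\e)=\begin{cases}\wh h(c)&\text{if $\pi'_v$ is unramified and $c(\pi'_v)$ maps to $c$},\\ 0&\text{if $\pi'_v$ is ramified.}\end{cases}
\end{equation}
Only finitely many elliptic data are unramified outside a given finite set.

\section{Positivity}

\subsection{Stable multiplicities}
In this subsection $H$ is any quasi-split group over $F$, possibly with a fixed unitary automorphic character on a central induced torus. We fix a real place $v_0$.

\begin{prop}\label{global}
Let $\nu$ be an infinitesimal character of $H(F\otimes\R)$ that satisfies {\rm(R)} at $v_0$.
\begin{enumerate}[(a)]
\item There are numbers $n(\phi,\pi')\geq0$ such that for cuspidal $f_{v_0}$ and arbitrary $f'$
\[ S^H_\nu(f_{v_0}\otimes f')=\sum_{\phi,\pi'}n(\phi,\pi')\,\Theta_\phi(f_{v_0})\tr\pi'(f'). \]
Here $\phi$ runs through the discrete series packets of $H(F_{v_0})$ and $\pi'$ through the irreducible representations of $H(\A^{v_0})$, with joint infinitesimal character $\nu$. In each level only finitely many $n(\phi,\pi')$ are non-zero.
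\item Let $H'$ be an inner form of $H$, and $K'\subset H'(\A_f)$ a level that is hyperspecial outside a finite set $S$. There is a level $K_H\subset H(\A_f)$, hyperspecial outside $S$ and independent of $\nu$, with the following property. Let $\tau$ be a discrete automorphic representation of $H'(\A)$ of level $K'$ and infinitesimal character $\nu$, with $\tau_{v_0}$ in the discrete series. Then $n(\phi,\pi')>0$ for some $\phi$ and some $\pi'$ of level $K_H$ that has the Satake parameters of $\tau$ outside $S$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H'$ be an inner form of $H$. We may assume that $H'_{v_0}$ has an elliptic maximal torus $T$, since otherwise cuspidal functions have zero orbital integrals. Put $X=H^1(\R,T_{\rm sc})$. As $T_{\rm sc}$ is anisotropic, $X$ is dual to $\wh T_{\rm ad}[2]$, which is the group of Galois invariants of $\wh T_{\rm ad}$.

\emph{Step 1: a family of inner forms.} The map $H^1(F,H'_{\rm sc})\to\prod_{v|\infty}H^1(F_v,H'_{\rm sc})$ is bijective, and $H^1(F_v,H'_{\rm sc})$ is trivial for finite $v$ \cite[Ch.\ 6]{PR}. So for $x\in X$ there is a global cocycle $y$ in $H'_{\rm sc}$ that is cohomologous to $x$ at $v_0$ and trivial elsewhere. Write $y_\sigma=b\,x_\sigma\sigma(b)^{-1}$ with $b$ an adelic point of $H'_{\rm sc}$ over $\bar F$, and let $H'_x$ be the twist of $H'$ by $y$. Conjugation by $b$ identifies $H'(\A^{v_0})$ with $H'_x(\A^{v_0})$ and embeds $T$ in $H'_{x,v_0}$.

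Let $\e$ be an endoscopic datum of $H$. Choose an inner twist $\Psi:H'\to H$ and $u_\sigma\in H_{\rm sc}(\bar F)$ with $\Psi\sigma(\Psi)^{-1}={\rm Int}(u_\sigma)$. Let $\gamma_\e$ be rational and $\gamma$ an adelic element related to it. The canonical adelic factor at $(\gamma_\e,\gamma)$ is the pairing of $s$ with the class of $g\,u_\sigma\sigma(g)^{-1}$, where $g$ conjugates $\Psi(\gamma)$ to a rational element \cite[\S6.3]{LS}.

For $H'_x$ we replace $u_\sigma$ by $\Psi(y_\sigma)u_\sigma$, $\gamma$ by $b\gamma b^{-1}$ and $g$ by $g\Psi(b)^{-1}$. If $\gamma_{v_0}\in T(\R)$, this multiplies the class by $x$. So we may use the same local factors for all $H'_x$ away from $v_0$, provided that at $v_0$ we use
\[ \Delta_x(\gamma_\e,\gamma)=\langle x,s_\gamma\rangle\,\Delta_1(\gamma_\e,\gamma),\qquad\gamma\in T(\R). \]
Here $s_\gamma\in\wh T_{\rm ad}[2]$ is the transport of $s$ by the admissible isomorphism taking $\gamma_\e$ to $\gamma$.

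\emph{Step 2: averaging.} Let $D$ be a discrete series representation of $H'(\R)$, given by a Harish-Chandra datum on $T$. The same datum defines a discrete series representation $D_x$ of $H'_x(\R)$. Let $f_x$ be a pseudo-coefficient of $D_x$ \cite{CD}, formed with a function on the split centre that does not depend on $x$. Then $t=\tr D_x(f_x)$ does not depend on $x$.

By Harish-Chandra's character formula, the orbital integral of $f_x$ at a regular $\gamma\in T(\R)$ is $(-1)^{q}\sum_{w\in W_x}a(w\gamma)$. Here $W_x$ is the real Weyl group of $T$ in $H'_x$, and the function $a$ is independent of $x$. So is the sign $(-1)^q$, because the Kottwitz sign is unchanged under twisting by $H'_{\rm sc}$. With $W$ the absolute Weyl group, the stable orbital integral of $f_x^\e$ at an element $\gamma_\e$ related to $\gamma$ is therefore
\[ (-1)^q\sum_{w\in W}\langle x,s_{w\gamma}\rangle\,\Delta_1(\gamma_\e,w\gamma)\,a(w\gamma). \]
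At all other regular elements it is zero. If $s$ is not central, every $s_{w\gamma}$ is a non-trivial character of $X$, so $\sum_xf_x^\e=0$. If $s$ is central, then $\e$ is the principal datum $H$ and $f_x^H=f_1^H$. Summing \eqref{stf} for the groups $H'_x$ gives
\[ |X|\,S^H_\nu(f_1^H\otimes f'^H)=\sum_{x}I^{H'_x}_\nu(f_x\otimes f'). \]

\emph{Step 3: the spectral side.} The right side vanishes unless a twist of $D$ by a character of the split centre has infinitesimal character $\nu_{v_0}$. We may assume that $D$ itself does. In particular $\nu_{v_0}$ is regular.

By \cite{SR}, an irreducible unitary representation with this infinitesimal character is a module $A_{\mathfrak q}(\lambda)$. A simple coroot of the Levi factor of $\mathfrak q$ would take the value $1$ on $\nu_{v_0}$. So by (R), $\mathfrak q$ is a Borel subalgebra and the representation is in the discrete series. Writing $m_x$ for the multiplicity in the discrete spectrum of $H'_x$, we obtain
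\begin{equation}\label{avg}
S^H_\nu(f_1^H\otimes f'^H)=\frac{t}{|X|}\sum_{x}\sum_{\pi'}m_x(D_x\otimes\pi')\tr\pi'(f').
\end{equation}

For (a) take $H'=H$, choose one $D$ in each packet $\phi$, and put $n(\phi,\pi')=|X|^{-1}\sum_xm_x(D_x\otimes\pi')$. Every cuspidal function has the stable orbital integrals of a finite sum of pseudo-coefficients of such $D$, so the formula follows. The finiteness is Harish-Chandra's theorem.

For (b), fix a transfer to $H$ of the characteristic function of $K'_S$, and choose $K_H$ so that it is bi-invariant under $K_{H,S}$. Apply \eqref{avg} with $D=\tau_{v_0}$ and $t=1$. At the other infinite places take a function $g*g^*$ with $\tau(g)\ne0$, and at the finite places of $S$ take the characteristic function of $K'_S$. Only finitely many systems of Satake parameters occur in \eqref{avg} and in (a). Outside $S$ take a spherical function whose Satake transform is $1$ on the system of $\tau$ and $0$ on the others. The right side of \eqref{avg} is then positive. So some term in (a) is non-zero, and this term has the required properties.
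\end{proof}

\subsection{Finite places}
Let $k$ be $p$-adic. Let $\mu$ define $P=MN$ as in \S2.2, and let $\e$ be a datum for $\wt G$ over $k$. Consider the $k$-rational cocharacters of $H$ that correspond to $\mu$ under an admissible map of maximal tori. They form finitely many $H(k)$-conjugacy classes, with representatives $\mu_i$. Each $\mu_i$ defines a parabolic subgroup $Q_i$ with Levi factor $L_i$, and $L_i$ underlies a datum $\e_i$ for $\wt M$.

\begin{lem}[cf.\ \cite{Hi}, \cite{Xu}]\label{ascent}
If $h$ is supported in $\wt M^+$ and its transfers $h^{\e_i}$ are supported in $L_i^+$, then $(h^\uparrow)^\e=\sum_i(h^{\e_i})^\uparrow$.
\end{lem}
\begin{proof}
The stable orbital integral of the left side at $\gamma$ is a sum over the $M(k)$-classes of elements $\delta\in\wt M^+$ related to $\gamma$. Such a $\delta$ transports $\mu$ to a rational cocharacter of the centraliser of $\gamma$. Any two such $\delta$ are conjugate under $M(\bar k)$, so this cocharacter depends only on $\gamma$. After conjugating $\gamma$ it is one of the $\mu_i$. Then $\gamma\in L_i^+$, and by ($\Delta$3) the sum is the stable orbital integral of $h^{\e_i}$ at $\gamma$.

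Conversely, suppose that $(h^{\e_j})^\uparrow$ contributes at $\gamma$. Then a stable conjugate of $\gamma$ in $L_j$ is related, for $(\wt M,\e_j)$, to an element of $\wt M^+$. So we are in the previous situation, and $j=i$.
\end{proof}

\begin{prop}\label{finite}
Let $\mathfrak s$ be a Bernstein component of a datum $\e_0$. There are a compact open subgroup $K\subset G(k)$ and, for each datum $\e$, a finite union $\mathfrak s(\e)$ of Bernstein components of $\e$, with the following property. Let $\pi'_0\in\mathfrak s$, and let $\Sigma$ be a finite set of pairs $(\e,\pi')$ with $\pi'$ an irreducible representation of $\e$. Then there is a function $f$ on $\wt G(k)$, with transfers $f^\e$, such that
\begin{enumerate}[(i)]
\item the twisted character of an irreducible $\pi$ vanishes on $f$ if $\pi^K=0$;
\item $\tr\pi'(f^\e)=0$ if $\pi'\notin\mathfrak s(\e)$;
\item $\tr\pi'(f^\e)\ge0$ for $(\e,\pi')\in\Sigma$, and $\tr\pi'_0(f^{\e_0})>0$.
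\end{enumerate}
\end{prop}

\begin{proof}
We add $(\e_0,\pi_0')$ to $\Sigma$. There is a parabolic subgroup $Q$ with Levi factor $L$ such that $r_Q\pi'_0$ has a supercuspidal constituent $\varrho$. The component $\mathfrak s$ allows only finitely many choices of $Q$ and of the inertial class of $\varrho$, so we may fix these.

Choose a generic cocharacter of the split centre of $L$ that defines $Q$. As $G^{\theta,0}$ is quasi-split, a multiple of it corresponds to a rational cocharacter $\mu$ of $G^\theta$. By genericity the datum $\e_L$ given by $L$ is elliptic for the resulting $\wt M$. Let $A$ be the split centre of $\wt M$.

The group $A(k)$ acts by translation on functions on $\wt M(k)$. Transfer intertwines this with an action on the functions on each datum, given by central translations multiplied by non-zero scalars \cite[\S5.1]{KS}. This action is defined by the transfer factor, so it commutes with the maps $\beta_*$.

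Let $\mathcal B$ be the space of functions on $\e_L$ that belong to the Bernstein component of $\varrho$ and are bi-invariant under a fixed small compact open subgroup. These functions are cuspidal, and $\mathcal B$ is a finitely generated $\C[A(k)]$-module. Apply (H1) to a finite set of generators. We get a compact open $K_M\subset M(k)$ such that for every $\varphi\in\mathcal B$ there is a $K_M$-bi-invariant function $h$ on $\wt M(k)$ with
\[ h^{\e'}=\sum_{\beta:\e_L\to\e'}\beta_*\varphi\qquad\text{for all data $\e'$ of }\wt M. \]

Consider the constituents of the $r_{Q_i}\pi'$ for $(\e,\pi')\in\Sigma$, and pull them back by all isomorphisms $\beta:\e_L\to\e_i$. This gives a finite set of representations of $\e_L$. By linear independence of characters there is $\varphi\in\mathcal B$ with trace $1$ on $\varrho$ and trace $0$ on the other members of this set.

Translating $\varphi$ and $h$ by $\mu(\varpi)^n$, for a uniformiser $\varpi$, and rescaling preserves this property. For large $n$ the function $h$ is then supported in $\wt M^+$, and each $\beta_*\varphi$ is supported in $L_i^+$. Put $f=h^\uparrow$. By Lemma \ref{ascent} and \eqref{cass},
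\[ \tr\pi'(f^\e)=\sum_i\ \sum_{\beta:\e_L\to\e_i}\tr(r_{Q_i}\pi')(\beta_*\varphi). \]
This vanishes unless the inertial support of $\pi'$ is one of the $(L_i,\beta_*\varrho)$, which gives (ii). For $(\e,\pi')\in\Sigma$, property ($\Delta$2) shows that each summand is the multiplicity of $\beta_*\varrho$ in $r_{Q_i}\pi'$. This gives (iii).

Finally, if $\tr\pi(f)\neq0$ then $(r_P\pi)^{K_M}\neq0$ by \eqref{cass}. By Jacquet's lemma, $\pi^K\ne0$ for any $K$ with an Iwahori decomposition and $K\cap M(k)\subset K_M$. This gives (i).
\end{proof}

\subsection{Infinite places}
Write $F_\infty=F\otimes\R$.

\begin{prop}\label{arch}
For finitely many data $\e$ over $F_\infty$, let $\Theta_\e$ be a stable finite combination of irreducible characters with non-negative coefficients. If the $\Theta_\e$ are not all zero, then the distribution $\Theta:f\mapsto\sum_\e\Theta_\e(f^\e)$ on $\wt G(F_\infty)$ is not zero.
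\end{prop}

\begin{proof}
Discard the data with $\Theta_\e=0$. Among the others choose one whose group $H_0$ has the largest sum of split ranks at the infinite places. A minimal Levi subgroup of $H_0$ is a torus. By \cite[Lemma 3.3.B]{KS} it is admissibly isomorphic to $T_\theta$ for a $\theta$-admissible maximal torus $T$ of $G$. Let $\wt M$ be the centraliser in $\wt G$ of the maximal split subtorus of $T^\theta$. We may assume that it is standard.

Let $Y\in\mathfrak t=\Lie T^\theta(F_\infty)$ be generic. By the Weyl integration formula,
\begin{equation}\label{wif}
\Theta(e^Y\theta)=\sum_\e\sum_j c_{\e,j}\,\Delta(e^{jY},e^Y\theta)\,\Theta_\e(e^{jY}),\qquad c_{\e,j}>0.
\end{equation}
Here $j$ runs through the admissible embeddings $T_\theta\to H$ up to stable conjugacy, and we have lifted $j$ linearly to $\Lie H_1$. The sum is not empty. By the choice of $H_0$, each $j(T_\theta)$ that occurs contains a maximal split torus of $H$ at every place. So it is a minimal Levi subgroup of $H$, and the datum for $\wt M$ defined by $(\e,j)$ is a torus.

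We compute $\Delta$ in $\wt M$ using ($\Delta$3). At a complex place $M$ is a torus. At a real place, let $\alpha$ be a simple root of $\wh M$ and $N\alpha$ the sum of its $\wh\theta$-orbit. Since $T^\theta$ is elliptic in $\wt M$, complex conjugation sends $N\alpha$ to its negative. Hence $N\alpha(s)=\pm1$. If $N\alpha(s)=1$, then $\alpha$ would restrict to a root of the dual endoscopic group \cite[\S1.3]{KS}, which is a torus. So $N\alpha(s)=-1$ for all simple $\alpha$.

These values determine the image of $s$ in ($\Delta$1). Thus the terms I and II and the $\epsilon$-factor are the same for all $(\e,j)$, and
\[ \Delta(e^{jY},e^Y\theta)=d(Y)\,e^{\ell_{\e,j}(Y)} \]
with $\ell_{\e,j}$ linear and with $d(Y)\neq0$ independent of $(\e,j)$.

Now let the real split part of $Y$ vary in a fixed open chamber, and fix $Y_0$ in that chamber. For each $(\e,j)$, the element $e^{jY}$ contracts the nilradical $\mathfrak n$ of a Borel subgroup of $H_1$. Let $\pi'$ be irreducible. By \cite[Thm.\ 3.6]{HS}, its normalised character at $e^{jY}$ is the alternating sum of the normalised characters of the finite-dimensional spaces $H_i(\mathfrak n,\pi')$. By Casselman's subrepresentation theorem, $H_0(\mathfrak n,\pi')\ne0$. On the split part, every exponent of $H_i$ with $i>0$ is an exponent of $H_0$ plus a non-empty sum of roots in $\mathfrak n$ \cite[Prop.\ 2.32]{HS}.

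So the character is a non-empty finite sum $\sum a_\ell e^{\ell(Y)}$ in which the terms maximising ${\rm Re}\,\ell(Y_0)$ have $a_\ell>0$. This property is preserved under multiplication by an exponential and under positive linear combinations. Therefore \eqref{wif}, divided by $d(Y)$, is a non-zero exponential sum.
\end{proof}

\section{Classical functoriality}

\subsection{Compatible levels}
Let $\e_0$ be a datum for $\wt G$ with group $H$ and a unitary $L$-embedding $\xi$. Assume that $\e_0$ is elliptic at a real place $v_0$; it is then elliptic over $F$. Let $H'$ be an inner form of $H$. We enlarge $S_0$ so that $H'$ and $\xi$ are unramified outside it.

Let $S\supset S_0$ be finite. In this section levels are hyperspecial outside $S$, and for $G$ they are equal to $K_v$ there. The next definition adapts that of \cite{Lu}.

\begin{defn}\label{compatible}
A level $K\subset G(\A_f)$ is Langlands compatible with a level $K'\subset H'(\A_f)$ if the following holds. Let $\tau$ be a discrete automorphic representation of $H'(\A)$ with $\tau^{K'}\ne0$, and let $\nu$ be the image of its infinitesimal character under $\xi$. Assume that $\tau_{v_0}$ is in the discrete series and that $\nu_{v_0}$ satisfies {\rm(R)}. Then there is an automorphic representation $\pi$ of $G(\A)$ such that
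\begin{itemize}
\item $\pi$ occurs in $I_\nu^{\wt G}$,
\item $\pi^K\neq0$, and
\item $c(\pi_v)=\xi(c(\tau_v))$ for all $v\notin S$.
\end{itemize}
\end{defn}

\begin{thm}\label{classical}
For every level $K'$ there exists a Langlands compatible level $K$.
\end{thm}

\begin{proof}
Let $K_H$ be given by Proposition \ref{global}(b). At a finite place $v\in S$, only finitely many Bernstein components contain a representation with vectors fixed by $K_H\cap H(F_v)$. Apply Proposition \ref{finite} to each of them and intersect the resulting compact open subgroups. This defines $K$.

Let $\tau$ be as in Definition \ref{compatible}, and put $c=(\xi(c(\tau_v)))_{v\notin S}$. By Proposition \ref{global}(b) there is a pair $(\phi_0,\pi'_0)$ for $\e_0$ with $n(\phi_0,\pi'_0)>0$, of level $K_H$, whose Satake parameters map to $c$. For finite $v\in S$ let $\mathfrak s_v(\e)$ be the sets attached by Proposition \ref{finite} to the component of $\pi'_{0,v}$.

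Every $\nu'\mapsto\nu$ satisfies (R) at $v_0$, so Proposition \ref{global}(a) applies to all terms of \eqref{stf}. Let $\Sigma$ be the set of triples $(\e,\phi,\pi')$ such that
\begin{itemize}
\item $\e$ is elliptic at $v_0$ and unramified outside $S$,
\item $n(\phi,\pi')>0$ and the infinitesimal character maps to $\nu$,
\item $\pi'$ is unramified outside $S$ in the sense of \eqref{fl}, and $\pi'_v\in\mathfrak s_v(\e)$ for all finite $v\in S$.
\end{itemize}
This set is finite and contains $(\e_0,\phi_0,\pi'_0)$.

For finite $v\in S$ choose $f_v$ by Proposition \ref{finite}, applied to the $v$-components of $\Sigma$. Only finitely many systems of Satake parameters for $G$ come from $\Sigma$ or occur in $I^{\wt G}_\nu$ in level $K$. Choose a spherical function $h^S$ whose Satake transform is $1$ at $c$ and $0$ at the others. Put $f^S=h^S*\mathbf 1_{K^S\theta}$, and let $f_{\rm fin}$ be the product of $f^S$ and the $f_v$. Define
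\[ \Theta_\e=\iota(\e)\sum_{(\e,\phi,\pi')\in\Sigma}n(\phi,\pi')\,\tr\pi'_{\rm fin}(f^\e_{\rm fin})\cdot\Theta_\phi\otimes\tr\pi'_{\infty}, \]
where $\pi'_\infty$ is the component at the infinite places other than $v_0$.

By Proposition \ref{finite}(iii) and \eqref{fl}, all coefficients are non-negative and $\Theta_{\e_0}\neq0$. By Propositions \ref{global}(a) and \ref{finite}(ii), $\Theta_\e$ agrees with $\iota(\e)\sum_{\nu'}S^\e_{\nu'}(\,\cdot\otimes f^\e_{\rm fin})$ on functions that are cuspidal at $v_0$. Cuspidal functions separate the $\Theta_\phi$, so $\Theta_\e$ is stable. For $f_\infty$ cuspidal at $v_0$, the formula \eqref{stf} now reads
\[ I^{\wt G}_\nu(f_\infty\otimes f_{\rm fin})=\sum_\e\Theta_\e(f_\infty^\e). \]

By Proposition \ref{arch} the right side is a non-zero distribution on $\wt G(F_\infty)$. By (H2) it is a combination of twisted characters that are elliptic tempered at $v_0$. So it is non-zero on some $f_\infty$ that is cuspidal at $v_0$.

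Hence some $\pi$ occurring in $I^{\wt G}_\nu$ has non-zero twisted trace on $f_{\rm fin}$. By Proposition \ref{finite}(i) we have $\pi^K\ne0$. By the choice of $h^S$, its Satake parameters are $c$.
\end{proof}

\begin{lem}\label{discrete}
In Definition \ref{compatible}, suppose that at some real place $v$ the character $\nu_v$ satisfies {\rm(R)} and is that of a discrete series representation of $G(F_v)$. Then $\pi_v$ is in the discrete series and $\pi$ is in the discrete spectrum.
\end{lem}
\begin{proof}
As $\pi_v$ is unitary, it is in the discrete series by the argument in Step 3 of Proposition \ref{global}. A summand of a representation unitarily induced from a proper parabolic subgroup has a unitary exponent along it, so it is not square integrable. Thus $\pi$ does not come from a proper Levi subgroup.
\end{proof}

\subsection{Solvable base change}

\begin{cor}\label{bc}
Let $H'$ be a connected reductive group over $F$ with quasi-split inner form $H$. Let $E/F$ be a solvable Galois extension in which the real place $v_0$ splits. Let $\tau$ be a discrete automorphic representation of $H'(\A)$ such that $\tau_{v_0}$ is a discrete series of regular weight. Then there is a discrete automorphic representation $\pi$ of $H(\A_E)$ whose infinitesimal character and almost all of whose Satake parameters are the base changes of those of $\tau$. Its level and the set of exceptional places are bounded in terms of $E$ and the level of $\tau$.
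\end{cor}
\begin{proof}
Suppose that $E/F$ is cyclic. Take $G=\Res_{E/F}H_E$, let $\theta$ be a generator of the Galois group, and take $s=1$. The endoscopic group is $H$, it is elliptic everywhere, and $\xi$ is the base change homomorphism. Theorem \ref{classical} gives $\pi$. By Lemma \ref{discrete} it is discrete, and it is a discrete series of regular weight at the places above $v_0$. So we may iterate along a tower of cyclic extensions.
\end{proof}

\section{$p$-adic Langlands functoriality}

From now on $F$ is totally real, $H'(F_\infty)$ is compact, and $G$ has an anisotropic maximal torus at every real place. The homomorphism $\xi$ is either as in \S4.1, or the base change to $G=\Res_{E/F}H_E$ for a totally real solvable Galois extension $E/F$. In the first case the datum is automatically elliptic at the real places.

Let $S$ be a finite set of places as in Section 4. Let $p$ be a prime below no place of $S$, such that $\Res_{F/\Q}G$ and $\Res_{F/\Q}H'$ are split over $\Q_p$. We write $(B,T)$ and $(B_H,T_H)$ for split Borel pairs of these two groups. We fix an isomorphism $\C\cong\C_p$, and all rigid spaces are reduced and over $\C_p$.

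\subsection{Definition}
Let $\T$ be the space of continuous characters of $T(\Q_p)$, and let $\mathcal H$ be the spherical Hecke algebra of $G$ away from $S$ and $p$. To a tame level $K^p$, Hansen \cite{Ha} attaches an eigenvariety $\E$ with a finite morphism $\kappa:\E\to\T$ and a homomorphism $\psi:\mathcal H\to\mathcal O(\E)$. We use two of its properties.

\begin{enumerate}[(E1)]
\item The sheaf $\kappa_*\mathcal O_\E$ is generated over $\mathcal O_\T$ by $\psi(\mathcal H)$.
\item Let $\pi$ be cuspidal and cohomological of tame level $K^p$, with infinitesimal character $\lambda+\rho$ for a dominant weight $\lambda$. Assume that $\pi_p$ embeds in the normalised induction of an unramified character $\chi$. If $\chi\lambda\delta_B^{-1/2}$ has non-critical slope, then this character and the Hecke eigenvalues of $\pi$ define a point of $\E$. If the valuations of the character are bounded, its slope is non-critical as soon as $\lambda$ is far enough from the walls.
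\end{enumerate}

The same construction for $H'$ gives $(\D,\kappa_H,\psi_H)$. This is the eigenvariety of \cite{Ch1} and \cite{Lo} that is used in \cite{Lu}. It has a further property.

\begin{enumerate}[(E1)]\setcounter{enumi}{2}
\item Every irreducible component of $\D$ contains a point of algebraic weight. Such a point has a basis of affinoid neighbourhoods $U$ that are finite over a connected affinoid open of weight space, with each irreducible component of $U$ surjecting onto it. Points of dominant algebraic weight and non-critical slope are classical.
\end{enumerate}

The dual of $\wh T_H\to\wh T$ is a surjection $N:T\to T_H$. Its pullback contains strictly dominant weights, and positive roots of $\wh H$ are restrictions of positive roots of $\wh G$.

The image under $\xi$ of a Frobenius element above $p$ centralises $\wh H$, so its $\wh G$-component lies in $\wh T$. Hence $\xi$ acts on unramified characters by $\chi\mapsto(\chi\circ N)\chi_0$ for a fixed $\chi_0$. In the same way it acts on infinitesimal characters by $\lambda+\rho_H\mapsto\lambda\circ N+\eta+\rho$ for a fixed $\eta\in X^*(T)\otimes\C$.

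\begin{lem}\label{eta}
The element $\eta$ lies in $X^*(T)$.
\end{lem}
\begin{proof}
Take a discrete parameter of $H$ at a real place whose image has regular infinitesimal character. The element $j\in W_\R$ acts by $-1$ on $\Lie\wh T_H$, which contains regular elements of $\Lie\wh G$. So it normalises $\wh T$. As $G$ has an anisotropic maximal torus, $j$ acts on $\wh T$ as $-w$ for a Weyl element $w$. This $w$ fixes a regular element, so $w=1$. The image parameter is therefore discrete, and its infinitesimal character lies in $\rho+X^*(T)$.
\end{proof}

Define a morphism $\xi_\T:\T_H\to\T$ by
\[ \xi_\T(\kappa)=\big((\kappa\,\delta_{B_H}^{1/2})\circ N\big)\cdot\chi_0\,\eta\,\delta_B^{-1/2}, \]
and let $\xi^*:\mathcal H\to\mathcal H_H$ be the map induced by $\xi$ on spherical Hecke algebras.

\begin{defn}[cf.\ \cite{Lu}]
A morphism $\zeta:\D\to\E$ is a $p$-adic Langlands transfer along $\xi$ if $\kappa\circ\zeta=\xi_\T\circ\kappa_H$ and $\zeta^*\circ\psi=\psi_H\circ\xi^*$.
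\end{defn}

By (E1) there is at most one such morphism.

\subsection{Construction of the $p$-adic transfer}

\begin{thm}\label{padic}
Let $\D$ be the eigenvariety of $H'$ of any tame level $K'^p$ that is hyperspecial outside $S$. There are a tame level $K^p$ for $G$ and a $p$-adic Langlands transfer $\zeta:\D\to\E$ to the eigenvariety of that level. It sends a Zariski-dense set of classical points to classical cuspidal points.
\end{thm}

\begin{proof}
Complete $K'^p$ by a hyperspecial subgroup at $p$. Let $K$ be a compatible level, given by Theorem \ref{classical} or Corollary \ref{bc}, and let $K^p$ be its part away from $p$.

Let $U\subset\D$ be as in (E3). For a constant $C$, let $Z_U$ be the set of points of $U$ with algebraic weight $\lambda$ such that $\langle\lambda\circ N,\alpha^\vee\rangle>C$ for all positive coroots $\alpha^\vee$ of $G$. These $\lambda$ include all lattice points in a translate of an open cone. So they are Zariski-dense in the image of $U$, and $Z_U$ is Zariski-dense in $U$.

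The valuations of $\kappa_H$ are bounded on $U$. So for large $C$ every $z\in Z_U$ comes from an automorphic representation $\tau$ of $H'(\A)$ of weight $\lambda$. Its component $\tau_p$ embeds in the induction of the unramified character $\chi=\kappa_H(z)\lambda^{-1}\delta_{B_H}^{1/2}$.

The valuation of $\chi$ is $-\lambda+O(1)$ in $X^*(T_H)\otimes\R$. Thus for large $C$ both $\chi$ and $(\chi\circ N)\chi_0$ are regular, and neither restricts to $|\cdot|^{\pm1}$ on a coroot. The two principal series are therefore irreducible \cite{Rod}. In particular $\tau_p$ is unramified.

By Lemma \ref{eta}, $\lambda\circ N+\eta$ is a regular dominant weight for large $C$. So (R) holds, and $\tau$ has a transfer $\pi$ of level $K$. By Lemma \ref{discrete} it is discrete, and it is a discrete series at all infinite places. Hence it is cohomological, and it is cuspidal by \cite{Wa}. Its component $\pi_p$ is the full induction of $(\chi\circ N)\chi_0$.

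The character attached to $\pi$ in (E2) is $\xi_\T(\kappa_H(z))$. Its valuations are bounded on $U$, so its slope is non-critical for large $C$. We get a point of $\E$ above $\xi_\T(\kappa_H(z))$ with eigenvalues $\psi_{H,z}\circ\xi^*$. By (E3) the union $Z$ of the sets $Z_U$ is Zariski-dense in $\D$.

Let $\mathcal Y\subset\D\times_\T\E$ be the closed subspace cut out by the functions $\psi(h)-\psi_H(\xi^*h)$ for $h\in\mathcal H$. It is finite over $\D$, and by (E1) its structure sheaf is a quotient of $\mathcal O_\D$. So $\mathcal Y\to\D$ is a closed immersion. Its image contains $Z$ and $\D$ is reduced, so it is an isomorphism. The projection $\D\cong\mathcal Y\to\E$ is the required morphism.
\end{proof}

\begin{rem}
The morphism $\zeta$ is also defined at classical points where {\rm(R)} fails. If the image of such a point has dominant weight and non-critical slope, the control theorem of \cite{Ha} places its Hecke eigenvalues in the classical cohomology of $G$. For example, a $p$-ordinary form of any weight on a definite group has a solvable totally real base change in the cohomology of the quasi-split form, for $p$ as above.
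\end{rem}

\end{document}
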